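\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\bar{\mathbb{F}}_p}
\newcommand{\V}{\mathbb{V}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\hh}{\mathsf{H}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\tr}{\operatorname{tr}}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cri}[thm]{Criterion}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The numerical index inequality and pure motives]{The numerical index inequality and the standard conjectures}
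\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge index theorem for surfaces has a conjectural generalization that mentions no cohomology: on a variety of dimension $2r$, a cycle $\alpha$ of codimension $r$ whose hyperplane section is numerically trivial should satisfy $(-1)^r\alpha^2\geq 0$. We show that this single inequality is equivalent to the existence of a Weil cohomology satisfying all of Grothendieck's standard conjectures. Over $\F$, it implies the conjectures of Lefschetz and K\"unneth type for $\ell$-adic cohomology throughout characteristic $p$, and with them the Tate conjecture for abelian varieties over finitely generated fields of characteristic $p$. Over $\C$, it implies that the Kuga--Satake correspondence of every projective K3 surface is algebraic. The inequality itself is not proved here.
\end{abstract}
\maketitle
\tableofcontents

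\section*{Introduction}

\subsection{} Grothendieck \cite{G} stated two standard conjectures. The conjecture of Lefschetz type, B, asserts that certain cycles exist. The conjecture of Hodge type asserts that a quadratic form on the existing cycles is positive. The first implies that the K\"unneth projectors are algebraic (conjecture C), and the two together imply that homological and numerical equivalence agree (conjecture D), see \cite{K}.

In \cite{A4}, Andr\'e uses O'Sullivan's non-abelian Rees construction to attach to a category of homological motives a space $\rm X$, which is a point exactly when D holds. His discussion meets several open problems: whether the group of numerical motives is an ordinary reductive group, whether numerical equivalence specializes, and whether Weil classes and Kuga--Satake correspondences are algebraic.

\subsection{} This paper shows that positivity, once stated in purely numerical terms, {\it produces cycles}.

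Let $k$ be an algebraically closed field. Unless otherwise stated, varieties are smooth, projective and connected. We write $N^r(Y)$ for the $\Q$-space of cycles of codimension $r$ modulo numerical equivalence. If $\dim Y=2r$, the {\it index inequality} for $Y$ is the following statement.

\smallskip
\noindent ${\rm I}(Y)$: {\it for every ample class $\eta$ and every $\alpha\in N^r(Y)$,}
$$\eta\,\alpha=0 \ \text{ in } N^{r+1}(Y)\quad\Longrightarrow\quad (-1)^r\deg(\alpha^2)\geq 0 .$$
We write ${\rm I}(k)$ if it holds for all $k$-varieties of even dimension.

For $r=1$ this is the Hodge index theorem. In general it follows from the standard conjectures. It is not a known consequence of Hodge theory over $\C$, because $\eta\alpha$ is only assumed to vanish numerically. On the other hand, it asks for no strict inequality, no Lefschetz decomposition, and nothing outside the middle dimension.

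\subsection{} Our first result (Theorem \ref{T1}) is that {\it ${\rm I}(k)$ holds if and only if there is a Weil cohomology on $k$-varieties that satisfies the weak and hard Lefschetz theorems and all the standard conjectures}. In particular, ${\rm I}(k)$ makes numerical motives tannakian, after the usual change of signs.

\subsection{} One then wants to return to the classical cohomologies. We prove that, for any Weil cohomology, {\it ${\rm C}(Y)$ and ${\rm I}(Y\times Y)$ imply ${\rm B}(Y)$} (Theorem \ref{T2}). This yields a new criterion for the space $\rm X$ to be a point (Criterion \ref{cri}).

It follows (Theorem \ref{T3}) that {\it ${\rm I}(\F)$ implies B and C for $\ell$-adic cohomology over all algebraically closed fields of characteristic $p$}. Thus, in characteristic $p$, the conjecture of Hodge type in its numerical form implies the conjecture of Lefschetz type. It also implies that numerical equivalence specializes in equal characteristic $p$. Combined with \cite{O1}, it implies the Tate conjecture for abelian varieties over finitely generated fields of characteristic $p$.

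\subsection{} Over $\C$, the K\"unneth projectors are not available and we argue differently. We show that, in suitable families, a class which is algebraic along enough divisors of the base must be algebraic everywhere, since otherwise one can write down a cycle of the wrong sign. By induction on orthogonal Shimura varieties, {\it ${\rm I}(\C)$ implies the Hodge conjecture for all powers of Kuga--Satake varieties of any rank, the algebraicity of the Kuga--Satake correspondence for every projective K3 surface, and the Hodge conjecture for all powers of such a surface} (Theorems \ref{T4} and \ref{T5}).

\subsection{} The closest earlier result is Smirnov's theorem that D implies B \cite{Sm}. From it we borrow the idea of studying the Lefschetz element inside the graded algebra of numerical correspondences, which is semisimple by Jannsen's theorem \cite{J}. Jannsen obtained a tannakian category by assuming C. Positivity modulo numerical equivalence has been studied on varieties already known to satisfy B, notably by Ancona \cite{An}. For abelian varieties the standard conjectures now follow from the Hodge conjecture in the CM case \cite{O1}. The Kuga--Satake correspondence is known to be motivated \cite{A1}, and to be algebraic in special families \cite{Fl}\cite{O2}; a proof announced for all K3 surfaces \cite{O3} has been withdrawn.

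\subsection{} All these results are implications or equivalences. We do not prove ${\rm I}(k)$, and so we obtain no new unconditional case of the standard conjectures. Even granting ${\rm I}(k)$, we do not reach conjecture D for Betti or $\ell$-adic cohomology, nor the algebraicity of general Weil classes over $\C$.

\section{The index inequality and numerical correspondences}

\subsection{The algebra of correspondences}\label{alg}

In this section and the next, motives are numerical motives with complex coefficients. They form a semisimple abelian category \cite{J}. Complex conjugation acts on the coefficients, and we set $M^\dagger=\bar M^\vee$.

Let $Y_1,\dots,Y_n$ be varieties of dimensions $d_i$, with ample classes $\eta_i$. Composition of correspondences makes
$$\sA=\bigoplus_{i,j}N^*(Y_i\times Y_j)\otimes\C$$
a finite-dimensional algebra. For a single variety we write $\sA(Y)$. We grade $\sA$ by placing $N^c(Y_i\times Y_j)$ in {\it degree} $2c-d_i-d_j$. It carries the following structures:
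\begin{itemize}
\item[-] the antilinear anti-involution $f^\dagger={}^t\bar f$, which preserves degrees;
\item[-] the element $L=\sum\Delta_*\eta_i$, of degree $2$, with $L^\dagger=L$;
\item[-] the trace $\tr$, given by intersection with the diagonals.
\end{itemize}
If $f,g$ are cycles on $Y_i\times Y_j$ and $\eta=\eta_i\times1+1\times\eta_j$, then
\begin{equation}\label{dict}
\eta\cdot f=Lf+fL,\qquad \deg(f\cdot\bar g)=\tr(g^\dagger f).
\end{equation}

A simple motive is not isomorphic to any of its non-trivial Tate twists, since $\Hom(h(Y),h(Y)(c))=0$ for $|c|>\dim Y$. Choose representatives $M_s$, modulo Tate twist, of the simple motives occurring in the $h(Y_i)$, and put
$$U_s(Y_i)=\bigoplus_r\Hom(M_s(-r),h(Y_i)),\qquad U_s=\bigoplus_iU_s(Y_i).$$
By semisimplicity,
\begin{equation}\label{blocks}
\sA=\prod_s\End(U_s).
\end{equation}
The grading of $\sA$ comes from gradings of the $U_s$, unique up to a shift: the $r$-th summand of $U_s(Y_i)$ has degree $2r-d_i$ plus a constant depending on $s$.

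On $\End(U_s)$, the form $\tr$ is $\delta_s$ times the matrix trace, where $\delta_s$ is the categorical dimension of $M_s$. One has $\delta_s\neq0$, because the intersection pairing is non-degenerate. One also has $\delta_s\in\Z$: an idempotent lifts to an idempotent correspondence on cohomology with coefficients in $\bar\Q_\ell\cong\C$, and the Lefschetz trace formula applies.

\subsection{Self-duality}

The following proposition is the main step. It concerns one polarized variety.

\begin{prop}\label{P1}
Let $Y$ have dimension $d$, and assume ${\rm I}(Y\times Y)$.

$1)$ The involution $\dagger$ preserves each factor $\End(U_s)$ of $\sA(Y)$.

$2)$ There is a unique normalization of the gradings of the $U_s$ for which the degree operator $\hh\in\sA(Y)$ satisfies $\hh^\dagger=-\hh$. The degrees are then integers, and
$$L^m:U_s^{-m}\to U_s^{m}$$
is bijective for every $m\geq0$.
\end{prop}

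\begin{proof}
On $U_s=U_s(Y)$ the degrees advance in steps of $2$. Let $\sigma\in\sA(Y)$ act on the successive steps of each $U_s$ by alternating signs. Conjugation by $\sigma$ multiplies elements of degree $2j$ by $(-1)^j$. Conjugation by $\sigma^\dagger$ does the same. Hence $z=\sigma^\dagger\sigma$ is central and invertible.

Let $\sZ$ be the algebra of elements of degree $0$ that commute with $L$. It is stable under $\dagger$. For $u\in\sZ$, the cycle $f=\sigma u$ has codimension $d$ and satisfies $Lf+fL=0$. By \eqref{dict}, the index inequality applies to its real and imaginary parts. Setting $\tau(u)=(-1)^d\tr(zu)$, we obtain
$$\tau(u^\dagger u)=(-1)^d\tr(f^\dagger f)\geq0\qquad(u\in\sZ).$$
So $(u,v)\mapsto\tau(v^\dagger u)$ is a positive semidefinite hermitian form on $\sZ$.

Decompose $U_s$ into {\it strings}, that is, into $\C[L]$-modules each generated by one homogeneous vector. Let $e\in\sZ$ be the projector onto one of them. The number $\tau(e)$ is a non-zero multiple of the length of this string. The Cauchy--Schwarz inequality
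$$|\tau(e)|^2\leq\tau(1)\,\tau(e^\dagger e)$$
therefore gives $\tau(e^\dagger e)\neq0$. Since $\dagger$ permutes the factors of \eqref{blocks}, and $e^\dagger e\neq 0$, it preserves $\End(U_s)$. This proves 1).

Let $\hh$ be the degree operator for any normalization. Since $\dagger$ preserves degrees, $\hh+\hh^\dagger$ is central, and it is a real scalar on each $U_s$. A unique shift makes it zero. The set of degrees of $U_s$ is then symmetric about $0$ and contained in one class modulo $2$, so it consists of integers. Moreover, the degrees occurring in $e^\dagger U_s$ are the opposites of those occurring in $eU_s$.

Finally, $ee^\dagger e$ is an endomorphism of degree $0$ of the string $eU_s$ which commutes with $L$. It is therefore a scalar, and this scalar is non-zero because $\tau(ee^\dagger e)=\tau(e^\dagger e)$. As $e$ and $e^\dagger$ have the same rank, $e^\dagger:eU_s\to e^\dagger U_s$ is an isomorphism of graded spaces. Thus each string is symmetric about $0$, which proves 2).
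\end{proof}

\begin{rem}\label{weight}
Let $M\subset h(Y)$ be the simple summand cut out by a rank one projector $e$ of degree $0$ with image in $U_s^m$. Then $e^\dagger$ has its image in $U_s^{-m}$, so that $(Y,e^\dagger)\cong M(m)$. Since $M^\dagger=(Y,e^\dagger)(d)$, we find
$$M^\dagger\cong M(d+m).$$
Under ${\rm I}(k)$, every simple motive $M$ thus has a well-defined {\it weight} $w$, characterized by $M^\dagger\cong M(w)$. We say accordingly that the elements of $U_s^m(Y)$ have weight $d+m$.
\end{rem}

\subsection{Signs}

We now assume ${\rm I}(k)$. The restriction to the middle dimension is easily removed.

\begin{lemma}\label{L1}
Let $\dim Y=2r+m$ with $m\geq0$, let $\eta$ be ample, and let $\alpha\in N^r(Y)\otimes\C$ satisfy $\eta^{m+1}\alpha=0$. Then $(-1)^r\deg(\alpha\bar\alpha\,\eta^m)\geq0$.
\end{lemma}

\begin{proof}
Let $h$ be the hyperplane class of $\mathbb P^m$. The cycle
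$$\beta=\sum_{j=0}^m(-1)^j\,\eta^j\alpha\times h^{m-j}$$
has middle codimension $r+m$ on $Y\times\mathbb P^m$, and it is killed by $\eta+h$. One has $\deg(\beta\bar\beta)=(-1)^m(m+1)\deg(\alpha\bar\alpha\eta^m)$.
\end{proof}

Return to the algebra $\sA$ of several varieties. Each of its factors meets some $\sA(Y_i)$, so it is stable under $\dagger$. Hence $\dagger$ is adjunction with respect to a non-degenerate hermitian form $\langle\,,\rangle$ on $U_s$, for which the $U_s(Y_i)$ are mutually orthogonal. Normalize the grading by $\hh^\dagger=-\hh$. This agrees with Proposition \ref{P1} on each $U_s(Y_i)$, and the form pairs degree $m$ with degree $-m$.

Call $x\in U_s^{-m}(Y_i)$ {\it primitive} if $m\geq 0$ and $L^{m+1}x=0$, and put $q(x)=\langle L^mx,x\rangle$. By Proposition \ref{P1}, $q$ is non-degenerate on the space of primitive elements of each degree. All the weights occurring in a given $U_s$ have the same parity.

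\begin{prop}\label{P2}
Let $x\in U_s(Y)$ and $x'\in U_s(Y')$ be non-zero primitive elements, of weights $w$ and $w'$. Then
$$(-1)^w\delta_s>0,\qquad (-1)^{(w-w')/2}\,q(x)\,q(x')>0.$$
\end{prop}

\begin{proof}
Let $-m$ and $-m'$ be the degrees of $x$ and $x'$. Let $f=x'x^*$ be the rank one operator $u\mapsto\langle u,x\rangle x'$. It has degree $-m-m'$, so it is a cycle of codimension $(w+w')/2$ on $Y\times Y'$. By \eqref{dict},
$$\eta\cdot f=(Lx')x^*+x'(Lx)^*.$$
It follows that $\eta^{m+m'+1}f=0$ and that
$$\deg(f\bar f\,\eta^{m+m'})=\binom{m+m'}{m}\,\delta_s\,q(x)\,q(x').$$
Lemma \ref{L1} gives $(-1)^{(w+w')/2}\delta_s\,q(x)q(x')\geq0$.

Taking $x=x'$ with $q(x)\neq0$ proves the first inequality. The second one follows with $\geq$ in place of $>$. Thus $q$ is semidefinite on each primitive space. Being non-degenerate, it is definite.
\end{proof}

\section{The numerical Weil cohomology}

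\subsection{Statement}

We use the definition of a Weil cohomology in \cite[3.3, 4.2.5]{A2}. It amounts to a tensor functor from Chow motives to finite-dimensional graded vector spaces over a field of characteristic $0$, such that varieties have cohomology in non-negative degrees and the Lefschetz motive goes to a line in degree $2$.

\begin{thm}\label{T1}
For an algebraically closed field $k$, the following are equivalent:

$a)$ the index inequality ${\rm I}(k)$ holds;

$b)$ there is a Weil cohomology on $k$-varieties which satisfies the weak and hard Lefschetz theorems, conjectures B, C and D, and the standard conjecture of Hodge type.

When they hold, numerical motives are graded by weight, and they form a tannakian category once the commutativity constraint is modified by the Koszul rule.
\end{thm}

The implication $b)\Rightarrow a)$ is immediate: by D, a cycle with $\eta\alpha=0$ in $N^{r+1}(Y)$ is primitive in cohomology. In the rest of this section we assume $a)$.

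\subsection{Weights and tensor products}

Let $h^i(Y)$ be the sum of the simple submotives of $h(Y)$ of weight $i$. It is the eigenspace of $\hh$ for the eigenvalue $i-d$. By Proposition \ref{P1},
\begin{equation}\label{HL}
L^{d-i}:h^i(Y)\stackrel{\sim}{\to}h^{2d-i}(Y)(d-i)\qquad(i\leq d),
\end{equation}
and there is an element $\Lambda\in\sA(Y)$ of degree $-2$ with $[L,\Lambda]=\hh$. Since $L^{d+1}=0$, we have $h^i(Y)=0$ for $i<0$. Since $L^d$ is a non-zero multiple of the class of a point of $Y\times Y$, we have $h^0(Y)={\bf 1}$.

\begin{lemma}\label{L2}
The motive $h^i(Y)\otimes h^j(Y')$ is pure of weight $i+j$.
\end{lemma}

\begin{proof}
Let $L,\hh,\Lambda$ be the operators of $Y\times Y'$, for the product polarization. Put
$$\hh_0=\hh_Y\otimes1+1\otimes\hh_{Y'},\qquad\Lambda_0=\Lambda_Y\otimes1+1\otimes\Lambda_{Y'}.$$
Then $[L,\Lambda_0]=\hh_0$ and $[\hh_0,L]=2L=[\hh,L]$. Hence $({\rm ad}\,L)^2$ kills $\Lambda_0-\Lambda$. But $\sA(Y\times Y')$ is an $\mathfrak{sl}_2$-module for the adjoint action of $(L,\hh,\Lambda)$, so $({\rm ad}\,L)^2$ is injective in degree $-2$. Therefore $\Lambda_0=\Lambda$ and $\hh_0=\hh$.
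\end{proof}

\subsection{The weak Lefschetz theorem}

The next argument extends the classical deduction, from the index theorem, that an ample divisor on a surface is connected.

\begin{lemma}\label{L3}
Let $\iota:Y'\to Y$ be a smooth hyperplane section, with $d=\dim Y\geq2$. Then $\iota^*:h^i(Y)\to h^i(Y')$ is a monomorphism for $i\leq d-1$ and an isomorphism for $i\leq d-2$.
\end{lemma}

\begin{proof}
Work in the algebra $\sA$ of $Y$ and $Y'$, both polarized by the hyperplane class. One has $\iota_*=(\iota^*)^\dagger$, $\iota_*\iota^*=L_Y$ and $\iota^*\iota_*=L_{Y'}$. The first assertion follows from \eqref{HL}.

For the second, fix $s$ and argue by induction on $i$. Put $m=d-1-i\geq1$. Let $E=U_s^{-m-1}(Y)$ and $E'=U_s^{-m}(Y')$ be the parts of weight $i$. The form $\langle L^m\cdot,\cdot\rangle$ on $E'$ is non-degenerate. So is its restriction to $\iota^*E$, which is the form $\langle L^{m+1}\cdot,\cdot\rangle$ on $E$. It suffices to show that any $y\in E'$ orthogonal to $\iota^*E$ is zero.

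By induction, $\iota^*E$ contains $LU_s^{-m-2}(Y')$. So $y$ is primitive. The element $x=\iota_*y$ has degree $1-m\leq0$ and weight $i+2$. For $v\in E$ we have
$$\langle L^mx,v\rangle=\langle L^my,\iota^*v\rangle=0.$$
Thus $L^mx=0$, and $x$ is primitive too. Now
$$q(x)=\langle L^{m-1}\iota^*\iota_*y,y\rangle=q(y).$$
If $y\neq0$, this number is non-zero. As the weights of $x$ and $y$ differ by $2$, the equality contradicts Proposition \ref{P2}.
\end{proof}

\subsection{End of the proof of Theorem \ref{T1}}

By Lemma \ref{L2}, the weight is a tensor grading, so we may modify the commutativity constraint by the Koszul rule. A simple motive of weight $w$ then has dimension $(-1)^w\delta_s$, which is a positive integer by Proposition \ref{P2}. By Deligne's criterion \cite[7.1]{D3}, the modified category has a fiber functor $\omega$ over some extension of $\C$.

Set $\bar H^i(Y)=\omega(h^i(Y))$. This is a Weil cohomology. It satisfies D because $\omega$ is faithful, weak Lefschetz by Lemma \ref{L3}, and hard Lefschetz by \eqref{HL}.

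The element $\Lambda$ is the unique solution of degree $-2$ of the equation $[[L,\Lambda],L]=2L$. This equation is linear with rational coefficients, so $\Lambda$ is a rational cycle. This gives B and C. Finally, the form of Lemma \ref{L1} is non-degenerate on primitive cycles by \eqref{HL}, hence definite. This is the conjecture of Hodge type. \qed

\begin{rem}
In particular, ${\rm I}(k)$ excludes orthosymplectic factors from the supergroup of numerical motives. This is statement S1 of \cite[4.2.1]{A4}. We do not claim that $\bar H$ has the classical Betti numbers in characteristic $0$.
\end{rem}

\section{Return to the classical cohomologies}

\subsection{From the K\"unneth projectors to the Lefschetz conjecture}

Let $H$ be any Weil cohomology. We omit Tate twists from the notation.

\begin{thm}\label{T2}
Assume that the K\"unneth projectors $\pi^i$ of $Y$ are algebraic and that ${\rm I}(Y\times Y)$ holds. Then, for $i\leq d=\dim Y$, the map $L^{d-i}:H^i(Y)\to H^{2d-i}(Y)$ is bijective and its inverse is algebraic. In other words, ${\rm B}(Y)$ holds.
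\end{thm}

\begin{proof}
Let $\hh'\in\sA(Y)$ be the numerical class of $\sum(i-d)\pi^i$. It satisfies $[\hh',u]=ju$ for $u$ of degree $j$. It also satisfies $\hh'^\dagger=-\hh'$, because ${}^t\pi^i=\pi^{2d-i}$. Its eigenvalues are integers. By the uniqueness in Proposition \ref{P1}, $\hh'=\hh$. So $\pi^i$ acts on each $U_s$ as the projector onto $U_s^{i-d}$.

By Proposition \ref{P1} again, the equation $\theta L^{d-i}\pi^i=\pi^i$ has a solution $\theta\in\sA(Y)$ of degree $2i-2d$. It therefore has a rational solution, which we represent by a cycle. The correspondence
$$\nu=\pi^i-\pi^i\theta L^{d-i}\pi^i$$
acts only on $H^i(Y)$, and it is numerically trivial. By the Lefschetz trace formula, all its powers have trace zero on $H^i(Y)$. So it is nilpotent there, and $(1+\nu+\nu^2+\cdots)\pi^i\theta$ is an algebraic left inverse of $L^{d-i}$. It is an inverse because $H^i(Y)$ and $H^{2d-i}(Y)$ have the same dimension.
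\end{proof}

\subsection{A criterion of semisimplicity}

Take $k=\C$ and Betti cohomology. Let $\sC$ be the category of K\"unneth motives \cite[4.2.2]{A4}, obtained by adjoining the K\"unneth projectors to algebraic correspondences. Its morphisms are given by K\"unneth-algebraic classes. Such a class is called numerically trivial if it is orthogonal to all K\"unneth-algebraic classes, and $\bar\sC$ denotes the corresponding quotient.

\begin{cri}\label{cri}
One has $\sC=\bar\sC$, so that the space $\rm X$ of the non-abelian Rees construction is a point, if and only if the index inequality holds for K\"unneth-algebraic classes.
\end{cri}

\begin{proof}
If $\sC=\bar\sC$, the inequality is a case of the Hodge--Riemann relations. Conversely, $\bar\sC$ is semisimple \cite[1.2.3]{A4}, so the proofs of Proposition \ref{P1} and Theorem \ref{T2} apply to K\"unneth-algebraic classes without change. These classes are therefore stable under the Lefschetz decomposition. By the Hodge--Riemann relations, the intersection pairing on them is non-degenerate.
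\end{proof}

\begin{rem}
Criterion 2 of \cite[3.4]{A4} assumes that a conjugation acts by $-1$ on the characters of a diagonalizable group. Remark \ref{weight} shows that the index inequality supplies a non-abelian form of this hypothesis: $\bar M\cong M^\vee$ for every simple motive $M$ of weight $0$.
\end{rem}

\subsection{Deformation in characteristic $p$}

In the rest of this section, $H$ is $\ell$-adic cohomology with $\ell\neq p$. The next proposition is a form of Andr\'e's deformation principle \cite{A1}\cite{A3}; the use of the decomposition theorem is close to \cite{dCM}. We give a proof because we may not assume that homological motives are semisimple.

\begin{prop}\label{P3}
Assume B for all varieties over $\F$. Let $U$ be a smooth connected affine $\F$-scheme, and let $\varphi:\sY\to U$ be smooth and projective with connected fibers. Let $\xi$ be a section of $R^{2r}\varphi_*\Q_\ell$ whose value at every closed point is a $\Q_\ell$-combination of cycle classes. Then the same holds at the geometric generic point.
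\end{prop}

\begin{proof}
In this proof, `algebraic' allows coefficients in $\Q_\ell$. Compactify $\varphi$ to a morphism $\bar\sY\to S$ of integral projective schemes, and put $n=\dim S$. Choose an alteration $g:Z\to\bar\sY$ with $Z$ smooth and projective \cite{dJ}, and let $f:Z\to S$ be the composite. Shrink $U$ so that $f$ is flat over $U$ and the $R^jf_*\Q_\ell$ are lisse there. Fix a closed point $s\in U$. Let $F$ be the operator of cup product with the class of the fiber $Z_s$.

\smallskip
{\it Step 1: there is an algebraic correspondence $\Theta$ on $Z$ with $F\Theta F=F$.}

Let $L$ be the Lefschetz operator of $Z$, and let $h$ be the operator given by an ample class of $S$. Then $h^n$ is a non-zero multiple of $F$. By the decomposition theorem \cite[5.4]{BBD}, we may choose an isomorphism $Rf_*\Q_\ell[\dim Z]\cong\bigoplus P_b[-b]$ with $P_b$ perverse. It gives a bigrading
$$H^*(Z)=\bigoplus H^{a,b},\qquad H^{a,b}=H^a(S,P_b),\quad|a|\leq n.$$
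The operator $h$ has bidegree $(2,0)$, and $L=\sum_{c\geq0}L_c$ with $L_c$ of bidegree $(c,2-c)$. The operators $h$ and $L_0$ commute. By the hard Lefschetz theorems for pure perverse sheaves \cite[5.4.10]{BBD}, they extend to commuting $\mathfrak{sl}_2$-triples, for the gradings $a$ and $b$ respectively. Call their lowering operators $\Lambda_h$ and $\Lambda_{L_0}$.

For $u\neq 0$, let $\gamma_u$ act on $H^{a,b}$ by $u^a$. Then
$$L(u):=\gamma_u(L+u^{-2}h)\gamma_u^{-1}=h+\sum u^cL_c$$
is a polynomial in $u$, and $L(0)=h+L_0$ satisfies hard Lefschetz. So the lowering operator $\Lambda(u)$ of $L(u)$ is a rational function of $u$, regular at $0$, with $\Lambda(0)=\Lambda_h+\Lambda_{L_0}$.

When $1/u$ is a positive integer, $L+u^{-2}h$ comes from an ample class. Its lowering operator $\Lambda_u$ is then algebraic, by ${\rm B}(Z)$. An operator of the form $h^nTh^n$ vanishes unless $a=-n$ and takes its values in $a=n$. Therefore
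$$h^n\Lambda(u)^nh^n=u^{-2n}\,h^n\Lambda_u^n\,h^n .$$
Thus, for infinitely many $u$, the left side lies in the vector space of operators $h^nTh^n$ with $T$ algebraic. It still lies there for $u=0$. Since $h^n\Lambda_h^jh^n=0$ for $j<n$, its value at $0$ is $h^n\Lambda_h^nh^n$, a non-zero multiple of $h^n$. This proves Step 1.

\smallskip
{\it Step 2.} For $\zeta\in H^*(Z)$, let $\rho(\zeta)$ be the restriction to $Y_s$ of the class $g_*(\zeta|_{f^{-1}U})$ on $\sY$. The map $\rho$ is induced by the cycle $Z_s$ on $Z\times Y_s$. Its values are invariant under monodromy.

Let $\psi$ be a section of $R^j\varphi_*\Q_\ell$. By the global invariant cycle theorem \cite[5.4]{BBD}, $g^*\psi$ is induced by a class $\tilde\psi\in H^j(Z)$. The projection formula gives
\begin{equation}\label{rho}
\rho(\tilde\psi)=\deg(g)\,\psi_s,\qquad {}^t\rho(\psi_s)=F\tilde\psi .
\end{equation}

The class $\zeta=\Theta\,{}^t\rho(\xi_s)=\Theta F\tilde\xi$ is algebraic, and $F(\zeta-\tilde\xi)=0$ by Step 1. By \eqref{rho}, $\rho(\zeta-\tilde\xi)$ is then orthogonal to every $\psi_s$. Geometric monodromy is semisimple \cite[3.4.13]{D2}, so Poincar\'e duality is non-degenerate on the invariants. Hence $\rho(\zeta)=\deg(g)\,\xi_s$. The algebraic class $g_*\zeta/\deg(g)$ on $\sY$ thus induces $\xi$ at $s$, and therefore at every point of $U$.
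\end{proof}

\subsection{The standard conjectures in characteristic $p$}

\begin{thm}\label{T3}
Assume ${\rm I}(\F)$, and let $\ell\neq p$.

$1)$ Conjectures B and C hold for the $\ell$-adic cohomology of every variety over every algebraically closed field of characteristic $p$.

$2)$ In a smooth projective family in characteristic $p$, a cycle on the geometric generic fiber is numerically trivial if and only if its specialization is.

$3)$ The $\ell$-adic Tate conjecture holds for every abelian variety over every finitely generated field of characteristic $p$.
\end{thm}

Only 3) uses \cite{O1}. The statement needed is that Tate classes on abelian varieties over finite fields are $\Q_\ell$-combinations of cycle classes. It follows from the main theorem of \cite{O1} by Milne's theorem \cite{Mi}.

\begin{proof}
1) Over $\F$, the K\"unneth projectors are polynomials in Frobenius with rational coefficients \cite{KM}. So Theorem \ref{T2} gives B over $\F$.

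Any other variety $Y$ is obtained by extension of scalars from the generic fiber of a smooth projective family $\sY\to U$ over $\F$. The inverse of $L^{d-i}$ is a section of the relative cohomology of $\sY\times_U\sY$, and it is algebraic at all closed points. By Proposition \ref{P3}, a $\Q_\ell$-combination of correspondences induces an isomorphism $H^{2d-i}(Y)\to H^i(Y)$. Invertibility is a Zariski open condition on the coefficients, so some $\Q$-combination also induces an isomorphism. As this holds for all $i\leq d$, ${\rm B}(Y)$ follows by \cite[2.9]{K}, and with it ${\rm C}(Y)$.

\smallskip
2) By 1), an algebraic class $\alpha\in H^{2r}(Y)$ has a Lefschetz decomposition $\alpha=\sum L^{r-j}\alpha_j$, with $\alpha_j$ primitive and algebraic of codimension $j$. Put
$$Q(\alpha)=\sum_j(-1)^j\deg(\alpha_j^2\,\eta^{d-2j})\in\Q .$$
This number does not change under specialization. Specializing to $\F$ and using Lemma \ref{L1}, we see that $Q\geq0$. Hence the zeros of $Q$ form the kernel of the associated bilinear form. By 1), this kernel consists exactly of the numerically trivial classes. So $\alpha$ is numerically trivial if and only if $Q(\alpha)=0$, and 2) follows.

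\smallskip
3) Spread the abelian variety out to an abelian scheme over a smooth base over a finite field. A Tate class extends to a section whose values at closed points are Tate classes, hence algebraic. By Proposition \ref{P3}, it is algebraic over a finite extension of the ground field. One concludes by pushing forward.
\end{proof}

\section{Applications to Kuga--Satake varieties and K3 surfaces}

In this section $k=\C$, cohomology is Betti cohomology with rational coefficients, and {\it we assume} ${\rm I}(\C)$.

\subsection{Abelian schemes over surfaces}\label{abs}

We use the following standard facts.

Abelian varieties satisfy B and D \cite{Li}. Let $f:A\to B$ be an abelian scheme over a variety, and write $R^b=R^bf_*\Q$. The eigenspaces of multiplication by integers give a decomposition $H^*(A)=\bigoplus H^a(B,R^b)$. It is multiplicative, it is compatible with base change, and its projectors are algebraic. A polarization defines an algebraic class $\theta\in H^0(B,R^2)$, and $\theta+\omega$ is ample when $\omega$ is sufficiently ample on $B$.

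In a smooth projective family, the locus where a flat section is algebraic is a countable union of closed subvarieties. If it is the whole base, the section is induced by a cycle on the total space. Both statements follow from the properness of the components of the relative Hilbert scheme.

The next proposition plays, for cycles, the role that the index theorem plays for coverings in Nori's weak Lefschetz theorem \cite{N}.

\begin{prop}\label{P4}
Let $A\to T$ be an abelian scheme over a surface, and let $\xi\in H^0(T,R^{2r})$. Suppose that $\xi$ is algebraic on all fibers above the support of a divisor $\delta$ with $\delta^2>0$. Then $\xi$ is algebraic on all fibers.
\end{prop}

\begin{proof}
Let $g$ be the relative dimension. Let $E\subset H^0(T,R^{2r})$ be the space of sections that are algebraic on all fibers. By B on the fibers, we may treat the Lefschetz components of $\xi$ separately. So assume that $\xi$ is primitive, and put $m=g-2r\geq0$.

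Consider the form $(x,y)=(-1)^r\int_{A_t}xy\,\theta^m$, which does not depend on $t$. At a point of the support of $\delta$, the class $\xi$ and the primitive elements of $E$ are Hodge classes. So the form is positive definite on their span. Suppose that $\xi\notin E$. After subtracting its projection onto the primitive part of $E$, we may assume that $(\xi,E)=0$ and $(\xi,\xi)>0$.

Put $\alpha=\delta\,\xi\in H^2(T,R^{2r})$. This is an algebraic class of codimension $r+1$ on $A$. Indeed, $\xi$ is algebraic on the pull-back of $A$ to the normalization of each component of $\delta$, and one pushes forward.

Let $\eta=\theta+\omega$ be ample on $A$. Note that $\dim A=2(r+1)+m$. Since $\theta^{m+1}\xi=0$ and $\omega^2\delta=0$,
$$\eta^{m+1}\alpha=(m+1)\,\omega\delta\,\theta^m\xi .$$
Here $\omega\delta$ is a zero-cycle on $T$. If $\beta$ is a cycle of codimension $r$ on $A$, its restriction to the fibers lies in $E$, and so $\deg(\eta^{m+1}\alpha\beta)=0$. Thus $\eta^{m+1}\alpha$ is numerically trivial. But
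$$(-1)^{r+1}\deg(\alpha^2\eta^m)=-\delta^2\,(\xi,\xi)<0,$$
which contradicts Lemma \ref{L1}.
\end{proof}

\subsection{Orthogonal Shimura varieties}\label{shim}

For the material recalled here, see \cite[Ch.~4 and 6]{H}. Let $V$ be a rational quadratic space of signature $(2,n)$, and let $C(V)$ be its Clifford algebra. Let $\mathcal D$ be a component of the space of oriented positive planes in $V_{\mathbb R}$. For a neat congruence subgroup $\Gamma\subset\Spin(V)(\Q)$, the quotient $S=\Gamma\backslash\mathcal D$ is smooth and quasi-projective of dimension $n$. The boundary of its Baily--Borel compactification has dimension at most $1$.

Over $S$ there is a Kuga--Satake abelian scheme $A$, with $H_1(A_s)=C(V)$, on which $\Spin(V)$ acts by left multiplication.\footnote{Using the even Clifford algebra replaces $A_s$ by a variety whose square is isogenous to $A_s$. This makes no difference below.} Left multiplication also embeds $\bigwedge^*V\cong C(V)$ equivariantly into $\End H_1(A_s)$.

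A vector $v\in V$ of negative norm defines a {\it special divisor} $S_v\subset S$, the image of the set of planes orthogonal to $v$. Since $C(V)=C(v^\perp)\oplus C(v^\perp)v$, the fibers of $A$ over $S_v$ are isogenous to squares of Kuga--Satake varieties of $v^\perp$.

Suppose that $n\geq4$. Let $T$ be a very general linear section of dimension $2$ of the Baily--Borel compactification. It is a smooth projective surface contained in $S$. It meets each special divisor in a curve, and the intersection of two distinct special divisors in a finite set. At each of its points, the space of rational $(0,0)$-classes in $V$ has dimension at most $2$.

\begin{lemma}\label{L4}
Let $\Sigma\subset T$ be a finite set, and let $T^\circ\subset T$ be a dense open subset. There is a nef divisor $\delta$ on $T$ with $\delta^2>0$, each of whose components lies in a special divisor, avoids $\Sigma$ and meets $T^\circ$.
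\end{lemma}

\begin{proof}
At each point of $\Sigma$, the rational $(0,0)$-classes form a negative definite space of dimension at most $2$. For such a space there are infinitely many primes at which all its non-zero values have even valuation. So there is a rational $c>0$ such that none of these spaces represents $-c$. The divisors $S_v$ with $v^2=-c$ avoid $\Sigma$. We use only these, and we discard the finitely many that contain a curve of $T\setminus T^\circ$.

As $V$ is isotropic, rational points are dense in the real quadric $v^2=-c$. On the other hand, the preimage in $\mathcal D$ of one special divisor is a locally finite union of hyperplane sections. Hence we can find a remaining special divisor $S_0$ which meets infinitely many others, $S_1,S_2,\dots$.

Each $S_0\cap S_j$ has dimension $n-2$, so its closure meets $T$. The intersection takes place in $S$, because $T\subset S$. Therefore some component $D_0$ of $T\cap S_0$ meets infinitely many distinct irreducible curves $D_j\neq D_0$, each contained in one of the divisors $S_1,S_2,\dots$.

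The $D_j$ with $j\neq0$ are linearly dependent in $N^1(T)$. So there is a class $F$ represented by two non-zero effective combinations of them with no common component. Such a class is nef, and $F\cdot D_0>0$. For $N$ large, $\delta=NF+D_0$ is nef and $\delta^2>0$.
\end{proof}

\subsection{The Hodge conjecture for Kuga--Satake varieties}

\begin{thm}\label{T4}
Assume ${\rm I}(\C)$. For every $V$ and every $s\in S$, the Hodge conjecture holds for all powers of $A_s$.
\end{thm}

\begin{proof}
Let $G_s\subset{\rm GL}(C(V))$ be the group fixing all algebraic classes on the powers of $A_s$. By D and tannakian duality, its invariants in even degree are exactly the algebraic classes \cite[Ch.~6]{A2}. It contains the Hodge group, and we must prove that they are equal.

\smallskip
{\it Step 1: $G_s\subset\Spin(V)$.} Since $\Spin(V)$ is reductive, this amounts to saying that all $\Spin(V)$-invariant classes on powers of $A_s$ are algebraic.

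For $n=3$, the group $\Spin(V)_\C$ is ${\rm Sp}_4$, and $C(V)_\C$ is a sum of copies of its standard representation. The invariants are generated in degree $2$, and they are algebraic by the Lefschetz $(1,1)$ theorem.

For $n<3$, add negative vectors to obtain a space $V_1\supset V$ of signature $(2,3)$. The corresponding abelian variety is isogenous to a power of $A_s$. So $G_s$ lies in the stabilizer of $C(V)$ in $\Spin(V_1)$, which is $\Spin(V)$.

For $n\geq4$, argue by induction. An invariant class defines a flat section $\xi$ over $S$. At a point of $S_v$ we have $G_s\subset\Spin(v^\perp)$ by induction, so $\xi$ is algebraic there. By Lemma \ref{L4} and Proposition \ref{P4}, $\xi$ is algebraic at every point of $T$. Since $T$ is very general, $\xi$ is algebraic at every point of $S$.

\smallskip
{\it Step 2.} This step follows the use of exterior powers in \cite{Va}\cite{O2}. Hodge classes in $\End H_1(A_s)$ are algebraic. Hence the image $\bar G_s$ of $G_s$ in ${\rm SO}(V)$ fixes all Hodge classes in $\bigwedge^*V$.

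Write $V=V_0\oplus V_{\rm tr}$, where $V_0$ is the space of Hodge classes, and let $E$ be the field of Hodge endomorphisms of $V_{\rm tr}$. By Zarhin's theorem \cite{Z}, $E$ is totally real or CM. The Hodge group of $V$ is accordingly ${\rm Res}\,{\rm SO}_E(V_{\rm tr})$ or ${\rm Res}\,{\rm U}_E(V_{\rm tr})$.

The group $\bar G_s$ fixes $V_0$ pointwise. If $E$ is CM, its imaginary elements are Hodge classes in $\mathfrak{so}(V)=\bigwedge^2V$, and they generate $E$. So $\bar G_s$ commutes with $E$. If $E$ is totally real, the top exterior power of each eigenspace of $E$ in $V_{\rm tr}\otimes\C$ lies in the complex span of the Hodge classes. So $\bar G_s$ preserves each eigenspace and acts on it with determinant $1$.

In both cases $\bar G_s$ lies in the Hodge group of $V$. The Hodge group of $A_s$ maps onto that of $V$ and contains $-1$. It therefore contains $G_s$.
\end{proof}

\subsection{The Kuga--Satake correspondence}

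Let $Y$ be a projective K3 surface, let $V\subset H^2(Y)(1)$ be its transcendental part, and let $A_Y$ be the Kuga--Satake variety of $V$. The inclusion $V\subset\End H_1(A_Y)$ and a polarization of $A_Y$ define a Hodge class
$$\kappa_Y\in H^2(Y)\otimes H^2(A_Y\times A_Y),$$
the {\it Kuga--Satake correspondence}.

\begin{thm}\label{T5}
Assume ${\rm I}(\C)$. For every projective K3 surface $Y$, the class $\kappa_Y$ is algebraic, and the Hodge conjecture holds for all the products $Y^a\times A_Y^b$.
\end{thm}

\begin{proof}
Surfaces and abelian varieties satisfy B, so the homological motives they generate form a semisimple category. If some embedding of $V$ in the cohomology of a power of $A_Y$ is algebraic, then $h(Y)$ belongs to the tensor category generated by $A_Y$. By Theorem \ref{T4}, both assertions then hold for $Y$.

We argue by induction on $\dim V=n+2$. Floccari \cite{Fl} has proved that the Kuga--Satake correspondence is algebraic when $V$ embeds isometrically in $\mathbb U^3\oplus\langle-c\rangle$ for some positive integer $c$, where $\mathbb U$ is the rational hyperbolic plane. This covers $n\leq3$. Indeed, a form of signature $(2,3)$ is isotropic, hence of the shape $\mathbb U\oplus\langle a,-b,-c\rangle$ with $a,b,c>0$, and one adds $\langle-a,b\rangle$.

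Let $n\geq4$, and use the notation of \S\ref{shim}. For $\Gamma$ small enough, there is a Zariski open subset $S^\circ\subset S$ carrying a smooth projective family of K3 surfaces $Y_s$. This family contains $Y$, and its $H^2(1)$ is the sum of the variation $\V$ defined by $V$ and of a constant algebraic part. The inclusion $\V\subset\End H_1(A)$ defines a flat family of Hodge classes $\kappa_s$. By induction,
\begin{equation}\label{ind}
\text{the Hodge conjecture holds for }Y_s\times A_s^2\text{ if }s\in S^\circ\cap S_v .
\end{equation}
Suppose that $\kappa_Y$ is not algebraic. Then $\kappa_t$ is not algebraic for a very general point $t$ of the very general surface $T$. We fix such a point and construct a cycle of the wrong sign.

\smallskip
{\it Step 1: set-up.} Put $T^\circ=T\cap S^\circ$. Let $\pi:B\to T$ be a smooth projective fourfold extending the K3 family over $T^\circ$. Let $P\to B$ be the pull-back of $A\times_SA$, and let $g$ be its relative dimension. We regard $\V$ as a subvariation of $R^2$ on $B$. It lies in the part $R^1\otimes R^1$, so it is primitive for the product polarization $\theta$.

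The Hodge structure $\V_t$ is simple with endomorphism field $\Q$, and $\V$ is not constant on $T$. By the theorem of the fixed part \cite{D1}, $H^0(B,\V)=0$. Dually, $H^8(B,\V)=0$.

Let $\sH$ be the space of Hodge classes in $H^2(B,\V)\subset H^4(P)$. Restriction to the fiber over $t$ maps $\sH$ to the line $\Q\kappa_t$. It is surjective, by the global invariant cycle theorem and the semisimplicity of polarizable Hodge structures \cite{D1}. Let $\sH_0$ be its kernel.

Let $\Sigma\subset T$ be the finite set above which $\pi$ has fibers of dimension $3$. Choose $\delta$ as in Lemma \ref{L4}.

\smallskip
{\it Step 2: for every $x\in\sH$, the class $\delta x$ is algebraic.} Let $D$ be a component of $\delta$. As $D$ avoids $\Sigma$ and meets $T^\circ$, the divisor $\pi^*D$ is integral. Let $B'$ be a resolution of it, and let $\pi':B'\to D'$ be the induced map to the normalization of $D$. By the projection formula, it suffices to show that the image $x'\in H^2(B',R^2)$ of $x$ is algebraic.

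By \eqref{ind}, $x'$ is algebraic on the fibers over a dense affine open subset $D''\subset D'$, above which $\pi'$ is a smooth family of K3 surfaces. Subtracting an algebraic class, we may assume that $x'$ vanishes on these fibers. Since $D''$ is an affine curve and $R^1\pi'_*\Q$ vanishes on it, the Leray spectral sequence shows that $x'$ vanishes above $D''$.

By \cite[III, 8.2.8]{D1} and semisimplicity, $x'$ is then a sum of Gysin images of Hodge classes in the groups $H^0(\tilde E,R^2)$. Here $\tilde E$ runs over resolutions of the components of the remaining fibers of $\pi'$. The abelian scheme is constant on each $\tilde E$, so these are Hodge classes of degree $2$ on abelian varieties. They are algebraic.

\smallskip
{\it Step 3: choice of a lift of $\kappa_t$.} Let $\omega$ be an ample class on $B$ such that $\eta=\theta+\omega$ is ample on $P$. We claim that the form
$$b(x,y)=\int_P\delta\,\omega\,x\,y\,\theta^{g-2}$$
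is positive semidefinite on $\sH$.

Since $\delta$ is nef, it is enough to prove this with $\delta$ replaced by the ample classes $\delta+\varepsilon\omega$ of $B$. The form is then a positive multiple of the integral of $xy\theta^{g-2}$ over the restriction $P_1$ of $P$ to a smooth complete intersection surface $B_1\subset B$. By the Lefschetz hyperplane theorem, $H^0(B_1,\V)=0$, and so $H^4(B_1,\V)=0$. It follows that $\eta^{g-1}x=0$ on $P_1$, that is, $x$ is primitive there. The claim follows from the Hodge--Riemann relations.

Because $b$ is semidefinite, we can choose $\kappa\in\sH$ which restricts to $\kappa_t$ and satisfies $b(\kappa,\sH_0)=0$.

\smallskip
{\it Step 4: the contradiction.} By Step 2, $\alpha=\delta\kappa$ is an algebraic class of codimension $3$ on $P$. Note that $\dim P=6+(g-2)$. Since $\theta^{g-1}\kappa=0$ and $H^8(B,\V)=0$,
$$\eta^{g-1}\alpha=(g-1)\,\delta\,\omega\,\kappa\,\theta^{g-2}.$$

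Let $\beta$ be a cycle of codimension $2$ on $P$. Take its component in $H^2(B,R^2)$, and apply the orthogonal projector of $R^2$ onto $\V$. This projector is induced by a relative correspondence, by Theorem \ref{T4}. We obtain an algebraic class $\beta'\in\sH$, with
$$\deg(\eta^{g-1}\alpha\beta)=(g-1)\,b(\kappa,\beta').$$
As $\kappa_t$ is not algebraic, $\beta'$ lies in $\sH_0$, and this number is zero. Thus $\eta^{g-1}\alpha$ is numerically trivial. Lemma \ref{L1} gives $\deg(\alpha^2\eta^{g-2})\leq0$.

On the other hand, $\kappa_t$ is a non-zero primitive Hodge class of codimension $2$ on $Y_t\times A_t^2$. Therefore
$$\deg(\alpha^2\eta^{g-2})=\delta^2\int_{Y_t\times A_t^2}\kappa_t^2\,\theta^{g-2}>0 .$$
This contradiction proves the theorem.
\end{proof}

\begin{rem}
Both inductions depend on having special subvarieties of codimension one. The Shimura variety of a unitary group of signature $(a,b)$ with $a,b\geq3$ has none. For this reason the method does not reach the general Weil classes considered in \cite[4.5]{A4}.
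\end{rem}

\end{document}
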